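\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=27mm]{geometry}
\usepackage{booktabs}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\ind}{\mathbf 1}
\newcommand{\Law}{\mathcal L}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\newenvironment{keypoint}{\par\smallskip\begin{quote}\small\noindent\textbf{Key point.}\ }{\end{quote}\smallskip}
\newcommand{\proofstep}[1]{\par\smallskip\noindent\textbf{#1}\ }

\title{\textbf{Correlation inequalities for all log-concave measures}\\[7pt]
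\large Reflection on fibres and conditionally independent labels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Gaussian correlation inequality holds for every even
log-concave probability measure $\mu$ on $\R^d$, and for any number of sets,
after one universal dilation. If $A_1,\dots,A_m$ are symmetric and convex, then
\[
 \mu\Bigl(\kappa\bigcap_{i=1}^mA_i\Bigr)\ge\prod_{i=1}^m\mu(A_i),
 \qquad \kappa=2+2\sqrt2 .
\]
A measure that is only centred satisfies the same inequality with $2\kappa$.

We find the optimal dilation in three cases. For two sets it is $2$. For slabs
it is $e$, which gives a sharp \v Sid\'ak--Khatri inequality for log-concave
canonical processes. For unconditional measures it is again $e$, even for
nonconvex decreasing events, and we determine the exact trade-off between the
dilation and an exponent on the right-hand side. Talagrand's small-ball
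estimate for Gaussian processes extends, as a consequence, to all symmetric
log-concave canonical processes.
\end{abstract}

\noindent{\small\textbf{Mathematics Subject Classification:} 60E15, 52A40, 60G17.\\
\textbf{Keywords:} correlation inequality; log-concave measures; canonical
processes; small-ball probabilities; mutual information.}

\tableofcontents

\medskip
\noindent\textbf{Guide to the paper.}
The results are stated in Section~\ref{sec:setting}.
Section~\ref{sec:transfer} reduces a statement about many sets to a coding
problem for one set. That problem is solved for general convex sets in
Sections~\ref{sec:fibres}--\ref{sec:labels} and for slabs in
Section~\ref{sec:slabs}. The unconditional case has its own proof, in
Section~\ref{sec:unconditional}. Optimality is established in
Section~\ref{sec:completion}, and the last two sections give applications and
list what remains open.

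\medskip
\noindent\textbf{The central estimate, in one line.}
For $X\sim\mu$ and a compact symmetric convex set $A$, we construct a random
vector $L$ with
\[
 \boxed{\quad X-L\in\kappa A\ \text{ almost surely},\qquad
 I(X;L)\le\log\frac1{\mu(A)}.\quad}
\]
When such vectors are drawn for several sets, their information costs add and
their dilations do not accumulate.

\section{Historical background and perspective}\label{sec:history}

\subsection{Dependent suprema and independent models}
Bednorz, Martynek and Meller \cite{BMM} proved Sudakov minoration for weighted
Orlicz balls by comparing the dependent vector with a product vector. Their
coupling works with one additive constraint, and they note that it has no
immediate analogue for several overlapping ones. They treat unconditional
vectors in \cite{BMM2}. For arbitrary log-concave vectors, Zhang \cite{Zhang}
has proved Lata\l a's comparison of weak and strong moments, and the
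Kannan--Lov\'asz--Simonovits conjecture has been settled; see \cite{BKL}.

These results control the mean, the upper tail and the fluctuations of a
supremum. We study its lower tail, that is, the probability that many
overlapping constraints hold together. A union bound says nothing once the
expected number of violated constraints exceeds one, and concentration
inequalities bound such small probabilities only from above. Our question is
whether dependence can make this probability much smaller than it is in the
independent model.

\subsection{The Gaussian correlation inequality}
For a centred Gaussian measure $\gamma$, dependence can only help:
\begin{equation}\label{eq:gci}
 \gamma\Bigl(\bigcap_iA_i\Bigr)\ge\prod_i\gamma(A_i)
 \qquad\text{for symmetric convex }A_i.
\end{equation}
This was proved for slabs by \v Sid\'ak \cite{Sidak} and Khatri \cite{Khatri},
and in general by Royen \cite{Royen}; see also \cite{LM}. Before Royen's work,
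Schechtman, Schlumprecht and Zinn \cite{SSZ} had obtained a version for two sets
with dilation $\sqrt2$. Li \cite{Li} extended it to
$\gamma(A\cap B)\ge\gamma(\alpha A)\gamma(\beta B)$ for $\alpha^2+\beta^2=1$.
Eskenazis, Nayar and Tkocz \cite{ENT} carried \eqref{eq:gci} over to products of
Gaussian mixtures. For product measures and decreasing events, the corresponding
statement is Harris's inequality \cite{Harris}.

Neither inequality holds for log-concave measures in general. Lewis and
Pritchard \cite{LP} showed that \eqref{eq:gci} fails for every compactly
supported measure not carried by a line. On generalized Orlicz balls the
absolute coordinates are even negatively associated, by Pilipczuk and
Wojtaszczyk \cite{PW}. In Section~\ref{sec:examples} we give two symmetric convex
sets with measures bounded below whose intersection has arbitrarily small
measure. Our results say that a universal dilation removes all of these negative
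effects.

\subsection{Where the ideas come from}
The argument for two sets decomposes a product measure along the fibres of the
sum map. This goes back to Rogers and Shephard \cite{RS} for volume, and it is
close to the Gaussian argument of \cite{SSZ}. Iterating it gives dilation $m$ for
$m$ sets, so a bound independent of $m$ needs another idea.

We use coding. Small balls and quantization were linked for Gaussian measures by
Dereich, Fehringer, Matoussi and Scheutzow \cite{DFMS}, through the
Cameron--Martin formula. Here a reflection on each fibre takes the place of that
formula. The device of interpolating conditional laws and then resampling a
label is taken from Zhang \cite{Zhang}, who credits the resampling to Hu, Wang
and Wu \cite{HWW}. Zhang applies it to affine payoffs under the measure itself.
We apply it on the fibres, which yields a hard constraint with no loss in the
information bound.

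For unconditional measures we use the monotone parametrization familiar from the
Pr\'ekopa--Leindler inequality and Borell's extensions of it \cite{Borell}. The
function $\lambda-1-\log\lambda$ that determines the constant is the Jacobian
term in the transport inequalities of Talagrand \cite{Tal96} and of
Cordero-Erausquin and Gozlan \cite{CG}. The constant $e$ is also the asymptotic
constant in Meyer's inequality for coordinate sections \cite{Meyer}, and our
lower bounds use his extremal body. We do not know of an earlier correlation
inequality for general log-concave measures with a dilation independent of the
number of sets.

\section{The setting and the principal theorems}\label{sec:setting}

\subsection{Measures and sets}
Throughout, $\mu$ is a probability measure on $\R^d$ with a log-concave density
$f$, and $X$ has law $\mu$. The measure is \emph{even} if $f(-x)=f(x)$. It is
\emph{unconditional} if $f$ is invariant under all changes of signs of the
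coordinates. By Pr\'ekopa's theorem \cite{Prekopa}, for nonempty convex sets
$F,F'$ and $0<\theta<1$,
\begin{equation}\label{eq:logconcave}
 \mu\bigl((1-\theta)F+\theta F'\bigr)\ge\mu(F)^{1-\theta}\mu(F')^{\theta}.
\end{equation}
A \emph{symmetric convex set} is a nonempty closed convex set $A$ with $A=-A$.
A nonempty closed set $A$ is \emph{solid} if $x\in A$ and $|y_j|\le|x_j|$ for all
$j$ imply $y\in A$. Solid sets need not be convex.

\subsection{The general inequality}
Put $\kappa=2+2\sqrt2$, so that $\kappa<4.83$.

\begin{theorem}[Correlation inequality]\label{thm:main}
Let $A_1,\dots,A_m$ be symmetric convex sets.
\begin{enumerate}
\item[(a)] If $\mu$ is even, then
\[
 \mu\Bigl(\kappa\bigcap_{i=1}^mA_i\Bigr)\ge\prod_{i=1}^m\mu(A_i).
\]
\item[(b)] For every log-concave $\mu$ and all $x_1,\dots,x_m\in\R^d$,
\[
 \mu\Bigl(\E X+2\kappa\bigcap_{i=1}^mA_i\Bigr)\ge\prod_{i=1}^m\mu(x_i+A_i).
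\]
\end{enumerate}
\end{theorem}
There is no normalization of $\mu$, no restriction on the size of the sets, and
no assumption on how the constraints overlap.

\subsection{Three sharp forms}
\begin{theorem}[Two sets]\label{thm:two}
Let $\mu$ be even, and let $A,B$ be symmetric convex sets. If $\alpha,\beta>0$
and $\alpha+\beta\le1$, then
\[
 \mu(A\cap B)\ge\mu(\alpha A)\,\mu(\beta B).
\]
Whenever $\alpha+\beta>1$, the inequality fails for some $\mu$, $A$ and $B$.
\end{theorem}

\begin{theorem}[Sharp \v Sid\'ak--Khatri inequality]\label{thm:slabs}
Let $\mu$ be even, $t_1,\dots,t_m\in\R^d$ and $a_1,\dots,a_m>0$. Then
\begin{equation}\label{eq:sidak}
 \PP\bigl(|\ip{t_i}{X}|\le e\,a_i\text{ for all }i\bigr)
 \ge\prod_{i=1}^m\PP\bigl(|\ip{t_i}{X}|\le a_i\bigr),
\end{equation}
and $e$ cannot be replaced by a smaller universal constant. For $0<\eps\le1$,
the inequality also holds with $1+\eps$ in place of $e$, if the right-hand side
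is raised to the power $4/\eps$.
\end{theorem}

For $K\ge1$ define
\begin{equation}\label{eq:cK}
 c_K=\sup_{0<\lambda\le1}\lambda^{K-1}e^{K(1-\lambda)}
    =e\,(1-1/K)^{K-1},
\end{equation}
with $0^0=1$. Thus $c_1=e$ and $1<c_K\le e^{1/K}$.

\begin{theorem}[Sharp Harris inequality]\label{thm:harris}
Let $\mu$ be unconditional, and let $A_1,\dots,A_m$ be solid. For every $K\ge1$,
\begin{equation}\label{eq:harris}
 \mu\Bigl(c_K\bigcap_{i=1}^mA_i\Bigr)\ge\prod_{i=1}^m\mu(A_i)^K .
\end{equation}
For each $K$, the constant $c_K$ is the smallest one valid in all dimensions,
even if the sets are required to be convex.
\end{theorem}

In the language of suprema, the first consequence is a comparison with the
independent model at every probability level.

\begin{corollary}\label{cor:sup}
Let $\mu$ be even, let $X^{(1)},\dots,X^{(m)}$ be independent copies of $X$, and
let $q_1,\dots,q_m$ be seminorms. For every $r>0$,
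\[
 \PP\Bigl(\max_iq_i(X)\le\kappa r\Bigr)\ge\PP\Bigl(\max_iq_i(X^{(i)})\le r\Bigr).
\]
If $q_i=|\ip{t_i}{\cdot}|$ for all $i$, then $\kappa$ may be replaced by $e$.
Moreover,
\[
 \E\prod_ig_i(X/\kappa)\ge\prod_i\E g_i(X)
\]
for nonnegative, even, quasi-concave, upper semicontinuous functions $g_i$.
\end{corollary}
\begin{proof}
For the first two statements, apply Theorems~\ref{thm:main} and~\ref{thm:slabs}
to the sets $\{q_i\le r\}$. For the last one, apply Theorem~\ref{thm:main} to the
sets $\{g_i\ge s_i\}$ and integrate over $s\in(0,\infty)^m$.
\end{proof}

\section{Why labels give a correlation inequality}\label{sec:transfer}
Write $H(P\,|\,Q)$ for relative entropy and $\Law$ for the law of a random
vector. The mutual information is
\[
 I(U;V)=H\bigl(\Law(U,V)\,\big|\,\Law(U)\otimes\Law(V)\bigr)
       =\E H\bigl(\Law(U\mid V)\,\big|\,\Law(U)\bigr).
\]
We use the chain rule, the data processing inequality, and two standard facts:
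\begin{align}
 H(P\,|\,Q)&\ge-\log Q(F)&&\text{if }P(F)=1,\label{eq:support}\\
 I(U;V)&\le H\bigl(\Law(U,V)\,\big|\,P\otimes Q\bigr)
 &&\text{for all probability measures }P,Q.\label{eq:product}
\end{align}

\begin{definition}
Let $B$ be a symmetric convex set and $h\ge0$. A \emph{$(B,h)$-label} for $X$ is
a random vector $L$, defined jointly with $X$, such that $X-L\in B$ almost surely
and $I(X;L)\le h$.
\end{definition}

The following form of Anderson's inequality \cite{Anderson} allows each set to
have its own centre.

\begin{lemma}[Centring]\label{lem:centring}
If $\mu$ is even and $B_1,\dots,B_m$ are symmetric convex sets, then
$\mu(\bigcap_i(\ell_i+B_i))\le\mu(\bigcap_iB_i)$ for all
$\ell_1,\dots,\ell_m\in\R^d$.
\end{lemma}
\begin{proof}
Let $F=\bigcap_i(\ell_i+B_i)$, which we may assume nonempty. Then
$\frac12F+\frac12(-F)\subset\bigcap_iB_i$ and $\mu(-F)=\mu(F)$.
Apply \eqref{eq:logconcave}.
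\end{proof}

\begin{lemma}[Transfer principle]\label{lem:transfer}
Suppose that $X$ has a $(B_i,h_i)$-label for each $i\le m$. Put
$B=\bigcap_iB_i$ and $h=\sum_ih_i$. Then $\mu(\E X+2B)\ge e^{-h}$.
If $\mu$ is even, then also $\mu(B)\ge e^{-h}$.
\end{lemma}
\begin{proof}
Draw the labels $L_1,\dots,L_m$ independently given $X$, and write
$L=(L_1,\dots,L_m)$. By \eqref{eq:product} and the chain rule,
\[
 I(X;L)\le\E H\Bigl(\bigotimes_i\Law(L_i\mid X)\,\Big|\,\bigotimes_i\Law(L_i)\Bigr)
 =\sum_iI(X;L_i)\le h .
\]
Given $L$, the vector $X$ lies in $F_L=\bigcap_i(L_i+B_i)$. Hence
\eqref{eq:support} gives
\begin{equation}\label{eq:cell}
 \E\log\mu(F_L)\ge-\E H\bigl(\Law(X\mid L)\,\big|\,\mu\bigr)=-I(X;L)\ge-h .
\end{equation}
If $\mu$ is even, then $\mu(F_L)\le\mu(B)$ by Lemma~\ref{lem:centring}, and the
second assertion follows.

In general, $X\in F_L$ implies $F_L\subset X+2B$. The function
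$G(x)=\log\mu(x+2B)$ is concave by \eqref{eq:logconcave}. Jensen's inequality and
\eqref{eq:cell} give $G(\E X)\ge\E G(X)\ge-h$.
\end{proof}

\subsection*{Plan for constructing a label}
Take $X\sim\mu$ and an independent vector $Y$ with the law of $\mu$ conditioned
on $A$. Relative to $\mu\otimes\mu$, this pair has entropy $\log(1/\mu(A))$. We
replace it by a pair $(X_1,X_2)$ with the same sum and no larger entropy, in
which both components are close to multiples of $X$ in the norm of $A$. The two
components then have small mutual information, although each nearly determines
the other. A fresh sample of $X_2$ given $X_1$ provides the label.

\section{Two external inputs}\label{sec:tools}
The first input is Pr\'ekopa's theorem, which gives \eqref{eq:logconcave} for
every probability measure with a log-concave density, and shows that marginals
of such densities are log-concave.

The second is displacement convexity of entropy
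\cite{McCann}, \cite[Section~9.4]{AGS}. Let $\sigma$ be a probability measure on
$\R^d$ with a log-concave density. Let $P_0,P_1$ be compactly supported
probability measures of finite entropy relative to $\sigma$, and let $(U_0,U_1)$
be their optimal coupling for the quadratic cost. For $0<\theta<1$,
\begin{equation}\label{eq:displacement}
 H\bigl(\Law((1-\theta)U_0+\theta U_1)\,\big|\,\sigma\bigr)
 \le(1-\theta)H(P_0\,|\,\sigma)+\theta H(P_1\,|\,\sigma).
\end{equation}
If $P_0$ and $P_1$ depend measurably on a parameter, then the coupling can be
chosen measurably as well \cite[Corollary~5.22]{Villani}.

\section{Reflection on the fibres of the sum}\label{sec:fibres}
For $s$ with $(f*f)(s)>0$, define
\begin{equation}\label{eq:fibre}
 \sigma_s(dy)=\frac{f(y)f(s-y)}{(f*f)(s)}\,dy .
\end{equation}
Under $\mu\otimes\mu$, this is the conditional law of the second component given
that the sum equals $s$. Its density is log-concave. It is invariant under the
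reflection $y\mapsto s-y$, whether or not $\mu$ is even.

\begin{proof}[Proof of the inequality in Theorem~\ref{thm:two}]
The right-hand side increases with $\alpha$ and $\beta$, so assume
$\alpha+\beta=1$. Let $X_1,X_2$ be independent with law $\mu$, and put
$S=X_1+X_2$. With $F_s=\alpha A\cap(s-\beta B)$, we have
\[
 \mu(\alpha A)\,\mu(\beta B)=\PP(X_2\in\alpha A,\ X_1\in\beta B)=\E\,\sigma_S(F_S).
\]
If $y_1,y_2\in F_s$ and $y=\alpha y_1+\beta(s-y_2)$, then
\[
 y-\beta s=\alpha y_1-\beta y_2\in\alpha A,\qquad
 y-\alpha s=-\alpha(s-y_1)+\beta(s-y_2)\in\beta B .
\]
Thus $F_s'=(\beta s+\alpha A)\cap(\alpha s+\beta B)$ contains
$\alpha F_s+\beta(s-F_s)$. Log-concavity and the reflection give
$\sigma_s(F_s')\ge\sigma_s(F_s)$. Therefore
\begin{align*}
 \mu(\alpha A)\,\mu(\beta B)
 &\le\PP\bigl(X_2-\beta S\in\alpha A,\ X_2-\alpha S\in\beta B\bigr)\\
 &=\PP\Bigl(X_2\in\bigl(\tfrac\beta\alpha X_1+A\bigr)\cap
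                 \bigl(\tfrac\alpha\beta X_1+B\bigr)\Bigr).
\end{align*}
Condition on $X_1$ and apply Lemma~\ref{lem:centring}.
\end{proof}

\section{A label for every symmetric convex set}\label{sec:labels}

\begin{proposition}\label{prop:label}
Let $A$ be a compact symmetric convex set, let $x_0\in\R^d$, and suppose that
$D=-\log\mu(x_0+A)$ is finite. Then $X$ has a $(\kappa A,D)$-label.
\end{proposition}
\begin{proof}
Fix $0<\theta<1$. Let $\nu=\mu(\,\cdot\mid x_0+A)$, let $Y\sim\nu$ be independent
of $X$, and put $S=X+Y$. The conditional law of $Y$ given $S=s$ is
$P_s=\sigma_s(\,\cdot\mid x_0+A)$. The map $(x,y)\mapsto(x+y,y)$ is a bijection,
so the chain rule gives
\begin{equation}\label{eq:chain}
 D=H(\mu\otimes\nu\,|\,\mu\otimes\mu)
  =H\bigl(\Law(S)\,\big|\,\mu*\mu\bigr)+\E H(P_S\,|\,\sigma_S).
\end{equation}

\proofstep{Interpolating with the reflected law.}
Let $\check P_s$ be the image of $P_s$ under $y\mapsto s-y$. Both measures are
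compactly supported. Since $\sigma_s$ is invariant under this map,
\[
 H(\check P_s\,|\,\sigma_s)=H(P_s\,|\,\sigma_s)=-\log\sigma_s(x_0+A),
\]
which is finite for $\Law(S)$-almost every $s$.
Introduce a random vector $Y'$ such that, given $S=s$, the pair $(Y,\,s-Y')$ is
the optimal coupling of $P_s$ and $\check P_s$. Then $Y'$ has conditional law
$P_s$, so $Y'\in x_0+A$ almost surely. Define
\begin{equation}\label{eq:pair}
 X_2=(1-\theta)Y+\theta(S-Y'),\qquad X_1=S-X_2=(1-\theta)X+\theta Y'.
\end{equation}
By \eqref{eq:displacement},
$H(\Law(X_2\mid S)\,|\,\sigma_S)\le H(P_S\,|\,\sigma_S)$ almost surely.
The new pair has the same sum as the old one. Applying the chain rule to it, and
using \eqref{eq:product} and \eqref{eq:chain}, we obtain
\begin{equation}\label{eq:info}
 I(X_1;X_2)\le H\bigl(\Law(X_1,X_2)\,\big|\,\mu\otimes\mu\bigr)\le D .
\end{equation}

\proofstep{A linear relation between the components.}
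Substitute $X=S-Y$ in \eqref{eq:pair}. The terms containing $S$ cancel in the
following combination:
\begin{equation}\label{eq:relation}
 \theta X_1-(1-\theta)X_2=\theta Y'-(1-\theta)Y\in(2\theta-1)x_0+A .
\end{equation}

\proofstep{Resampling.}
Draw $\widetilde X_2$ from $\Law(X_2\mid X_1)$, independently of all the other
variables given $X_1$. Then $(X_1,\widetilde X_2)$ has the law of $(X_1,X_2)$,
and $X\to X_1\to\widetilde X_2$ is a Markov chain. Set
\[
 L=\frac{\widetilde X_2-(1-\theta)x_0}{\theta}.
\]
Data processing and \eqref{eq:info} give
$I(X;L)\le I(X_1;\widetilde X_2)\le D$.

By \eqref{eq:relation}, the vector
$w=\theta X_1-(1-\theta)\widetilde X_2-(2\theta-1)x_0$ lies in $A$ almost surely.
Since $X=(X_1-\theta Y')/(1-\theta)$, a direct substitution yields
\[
 X-L=\frac{w}{\theta(1-\theta)}-\frac{\theta}{1-\theta}(Y'-x_0)
 \in\frac{1+\theta^2}{\theta(1-\theta)}\,A .
\]
For $\theta=\sqrt2-1$, the last coefficient is $2+2\sqrt2$.
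\end{proof}

\begin{keypoint}
The estimate \eqref{eq:info} controls the dependence of $X_2$ on $X_1$, and not
its dependence on $X$. Resampling removes all dependence on $X$ that does not
pass through $X_1$. The relation \eqref{eq:relation} survives because it is a
property of the joint law of the pair.
\end{keypoint}

\section{An optimal label for a slab}\label{sec:slabs}
For a slab it is enough to round one linear functional, and the cost of
rounding can be computed for the extremal law.

\begin{proposition}\label{prop:slab}
Let $\mu$ be even, $t\ne0$, $a>0$, $A=\{x:|\ip tx|\le a\}$ and $D=-\log\mu(A)$.
Then $X$ has an $(eA,D)$-label. For $0<\eps\le1$, it also has a
$((1+\eps)A,\,4D/\eps)$-label.
\end{proposition}
\begin{proof}
Put $\xi=\ip tX$ and fix $\rho>1$. Let $N$ be the integer nearest to
$\xi/(2\rho a)$, and set $L=2\rho aN\,t/|t|^2$. Then $X-L\in\rho A$, and $I(X;L)$
equals the Shannon entropy $\mathsf H(N)$. If $\mu(A)=1$, then $N=0$ and we are
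done. Otherwise write
\[
 \PP(|\xi|>a)=e^{-u},\qquad v=\rho u,\qquad J(s)=-\log(1-e^{-s}).
\]
Here $0<u<\infty$ and $D=J(u)$.

\proofstep{Reduction to the two-sided exponential law.}
The tail of $|\xi|$ is log-concave on $[0,\infty)$ and equals one at zero.
Consequently $\PP(|\xi|>ra)\le e^{-ru}$ for $r\ge1$, and
\[
 \PP(|N|\ge k)\le e^{-(2k-1)v}\qquad(k\ge1).
\]
Equality holds for the following distribution $\pi$ on the integers:
\[
 \pi_0=1-e^{-v},\qquad
 \pi_{\pm k}=\tfrac12e^{-(2k-1)v}(1-e^{-2v})\quad(k\ge1).
\]
The sequence $-\log\pi_k$ is nondecreasing in $|k|$. Gibbs' inequality and the
tail comparison therefore give
$\mathsf H(N)\le\E[-\log\pi_N]\le\mathsf H(\pi)$. Summing the geometric series,
\begin{align}
 \mathsf H(\pi)
 &=J(v)+e^{-v}\Bigl(\log\frac2{1+e^{-v}}+v\coth v\Bigr)\notag\\
 &=J(v)+g(v)+e^{-v}\omega(v),\label{eq:entropy}
\end{align}
where
\[
 g(v)=\frac v{e^v-1},\qquad
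 \omega(v)=\frac v2\tanh\frac v2-\log\cosh\frac v2 .
\]
We have $\omega(0)=0$, $\omega'(v)=v/(4\cosh^2(v/2))$ and
$\omega(\infty)=\log2$. Hence $\omega(v)\le\min\{v^2/8,\log2\}$.

\proofstep{The dilation $\rho=e$.}
Since
\[
 \frac{g'(s)}{g(s)}=\frac1s-\frac12\coth\frac s2-\frac12\le-\frac12,
\]
the function $g$ decreases, and for $0<s\le v$,
\[
 g(s)-g(v)\ge\tfrac12(v-s)g(v)\ge\tfrac12(v-s)ve^{-v}.
\]
For $v=eu$ we have $\int_u^vds/s=1$ and $\int_u^v(v-s)\,ds/s=v/e$. Therefore
\[
 J(u)-J(v)=\int_u^vg(s)\,\frac{ds}s
 \ge g(v)+\frac{v^2e^{-v}}{2e}\ge g(v)+e^{-v}\omega(v),
\]
because $2e<8$. By \eqref{eq:entropy}, $\mathsf H(N)\le J(u)=D$.

\proofstep{The dilation $\rho=1+\eps$.}
Use $g(v)\le(1+v)e^{-v}$, $v\le2u$ and $e^{-u}\le J(u)$ to get
\[
 g(v)+e^{-v}\omega(v)\le(2+2u)e^{-\eps u}e^{-u}
 \le\Bigl(2+\frac2{e\eps}\Bigr)e^{-u}\le\frac3\eps J(u).
\]
Since $J(v)\le J(u)$, this gives $\mathsf H(N)\le4D/\eps$.
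\end{proof}

\section{Unconditional measures: a monotone correction}\label{sec:unconditional}
For solid sets we can move a point into all the sets at once by taking a
coordinatewise minimum, denoted by $\wedge$. Fix $K\ge1$ and an integer $N\ge2$,
and put
\[
 c=c_{K,N}=\sup_{0<\lambda\le1}\lambda^{K-1}
 \Bigl(\frac{N-1+\lambda}N\Bigr)^{-NK}.
\]
Then $c\ge1$, and
\begin{equation}\label{eq:jacobian}
 \min\{1,c\lambda\}\Bigl(\frac{N-1+\lambda}N\Bigr)^{NK}\ge\lambda^K
 \qquad(\lambda>0).
\end{equation}
For $c\lambda\ge1$ this is the arithmetic--geometric mean inequality, and for
$c\lambda<1$ it follows from the definition of $c$. Also $c_{K,N}\to c_K$ as
$N\to\infty$, because $((N-1+\lambda)/N)^N\to e^{\lambda-1}$ uniformly on $[0,1]$.

\begin{lemma}\label{lem:PL}
Let $u,u_1,\dots,u_m,v,w$ be nonnegative Borel functions on $[0,\infty)^d$, each
bounded by an exponentially decaying function of $|x|$. Suppose that for all
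$x,y_1,\dots,y_m\in[0,\infty)^d$,
\begin{equation}\label{eq:hypothesis}
 v(x\wedge cy_1\wedge\dots\wedge cy_m)
 \prod_{i=1}^mw\Bigl(\frac{(N-1)x+y_i}N\Bigr)^{NK}
 \ge u(x)^{1+mK(N-1)}\prod_{i=1}^mu_i(y_i)^K .
\end{equation}
Then
\begin{equation}\label{eq:conclusion}
 \Bigl(\int v\Bigr)\Bigl(\int w\Bigr)^{mNK}
 \ge\Bigl(\int u\Bigr)^{1+mK(N-1)}\prod_{i=1}^m\Bigl(\int u_i\Bigr)^K .
\end{equation}
\end{lemma}
\begin{proof}
We may assume that the right-hand side of \eqref{eq:conclusion} is positive.

\proofstep{Dimension one.}
Let $x(t)$ and $y_i(t)$, $0<t<1$, be the quantile functions of the probability
densities proportional to $u$ and $u_i$. They are increasing, and for almost
every $t$,
\[
 u(x(t))\,x'(t)=\int u,\qquad u_i(y_i(t))\,y_i'(t)=\int u_i .
\]
The functions $z=x\wedge cy_1\wedge\dots\wedge cy_m$ and $p_i=((N-1)x+y_i)/N$ are
also increasing. At almost every $t$, the derivative $z'$ equals one of
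$x',cy_1',\dots,cy_m'$. With $\lambda_i=y_i'/x'$, we thus have
\[
 \frac{z'}{x'}\ge\prod_i\min\{1,c\lambda_i\},\qquad
 \frac{p_i'}{x'}=\frac{N-1+\lambda_i}N .
\]
By \eqref{eq:jacobian},
\[
 z'\prod_i(p_i')^{NK}\ge(x')^{1+mK(N-1)}\prod_i(y_i')^K .
\]
Multiply this by \eqref{eq:hypothesis}. It follows that, almost everywhere,
\[
 \bigl(v(z)z'\bigr)\prod_i\bigl(w(p_i)p_i'\bigr)^{NK}
\]
is at least the right-hand side of \eqref{eq:conclusion}. Take the root of order
$1+mNK$, integrate in $t$ and apply H\"older's inequality. Monotonicity gives
$\int_0^1v(z)z'\le\int v$ and $\int_0^1w(p_i)p_i'\le\int w$, so
\eqref{eq:conclusion} follows.

\proofstep{Induction on the dimension.}
Both operations in \eqref{eq:hypothesis} act coordinatewise. We carry out the
induction in the slightly more general form in which the $i$th factor $w$ is
replaced by a function $w_i$, and $(\int w)^{mNK}$ by $\prod_i(\int w_i)^{NK}$.
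The one-dimensional proof above applies to this form without change.

Fix the last coordinates of $x,y_1,\dots,y_m$. The corresponding sections satisfy
the hypothesis in dimension $d-1$. The resulting inequality says that the
marginals on the last coordinate satisfy the hypothesis in dimension one.
The one-dimensional case and Fubini's theorem complete the proof.
\end{proof}

\begin{proof}[Proof of \eqref{eq:harris}]
Put $A=\bigcap_iA_i$. On the positive orthant take
\[
 u=w=f,\qquad u_i=f\ind_{A_i},\qquad v=f\ind_{cA}.
\]
Log-concave densities decay exponentially, so only \eqref{eq:hypothesis} needs
checking. Its right-hand side vanishes unless $y_i\in A_i$ for all $i$. In that
case $z=x\wedge cy_1\wedge\dots\wedge cy_m$ belongs to $cA$, because the sets are
solid. An unconditional log-concave function is nonincreasing in each coordinate
on the orthant, so $v(z)=f(z)\ge f(x)$. Log-concavity gives
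\[
 f\Bigl(\frac{(N-1)x+y_i}N\Bigr)^N\ge f(x)^{N-1}f(y_i),
\]
and \eqref{eq:hypothesis} follows.

Each integral over the orthant is $2^{-d}$ times the corresponding integral over
$\R^d$. These factors cancel in \eqref{eq:conclusion}, leaving
$\mu(c_{K,N}A)\ge\prod_i\mu(A_i)^K$. Let $N\to\infty$. Since $A$ is closed and
solid, the sets $rA$ decrease to $c_KA$ as $r\downarrow c_K$, which proves
\eqref{eq:harris}.
\end{proof}

\section{Completion of the proofs}\label{sec:completion}

\subsection{The inequalities}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
In part (a) put $x_i=0$. We may assume $\mu(x_i+A_i)>0$ for all $i$. If the sets
are compact, Proposition~\ref{prop:label} supplies a
$(\kappa A_i,-\log\mu(x_i+A_i))$-label for each $i$, and
Lemma~\ref{lem:transfer} gives both assertions. In general, intersect each $A_i$
with a centred Euclidean ball and let its radius tend to infinity.
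\end{proof}

The inequalities of Theorem~\ref{thm:slabs} follow in the same way from
Proposition~\ref{prop:slab} and Lemma~\ref{lem:transfer}, after discarding the
indices with $t_i=0$.

\subsection{Optimality of the constants}
All three lower bounds use the uniform measure $\mu$ on the unit ball $B_1^n$ of
$\ell_1^n$, whose volume is $2^n/n!$. For a set $J$ of $k$ coordinates,
\begin{equation}\label{eq:tube}
 \mu\bigl(|x_j|\le\delta\text{ for all }j\in J\bigr)
 =(1+o(1))\frac{n!}{(n-k)!}\,\delta^k\qquad(\delta\downarrow0).
\end{equation}
For $k\ge1$, the sum $\sum_{j\in J}|X_j|$ has the law of the $k$th smallest of
$n$ independent uniform variables on $[0,1]$. Hence
\begin{equation}\label{eq:binomial}
 \mu\Bigl(\sum_{j\in J}|x_j|\le r\Bigr)=\PP\bigl(\operatorname{Bin}(n,r)\ge k\bigr),
 \qquad0<r<1 .
\end{equation}

\proofstep{Two sets.}
Let $A$ impose $|x_j|\le\delta$ on $k$ coordinates, and let $B$ impose the same
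bound on the others. If the inequality of Theorem~\ref{thm:two} holds for
$\alpha,\beta$, then \eqref{eq:tube} gives $\binom nk\alpha^k\beta^{n-k}\le1$.
Summing over $k$ yields $(\alpha+\beta)^n\le n+1$ for all $n$. Thus
$\alpha+\beta\le1$.

\proofstep{Slabs.}
Suppose \eqref{eq:sidak} holds with $C$ in place of $e$, and apply it to the $n$
slabs $\{|x_j|\le\delta\}$. By \eqref{eq:tube}, $n!\,C^n\ge n^n$. Letting
$n\to\infty$ gives $C\ge e$.

\proofstep{The trade-off in Theorem~\ref{thm:harris}.}
Suppose \eqref{eq:harris} holds with $C$ in place of $c_K$. Let $n=mk$, split the
coordinates into $m$ blocks $J_i$ of size $k$, and for $0<\lambda<1$ put
\[
 A_i=\Bigl\{x:\sum_{j\in J_i}|x_j|\le\lambda/m\Bigr\}.
\]
These sets are solid and convex. Since $C\bigcap_iA_i\subset C\lambda B_1^n$, we
get $(C\lambda)^k\ge\mu(A_1)^K$. Let $m\to\infty$ with $k$ fixed. By
\eqref{eq:binomial} and the Poisson limit,
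\[
 (C\lambda)^k\ge\Bigl(e^{-\lambda k}\frac{(\lambda k)^k}{k!}\Bigr)^K .
\]
Take $k$th roots and let $k\to\infty$. This gives
$C\ge\lambda^{K-1}e^{K(1-\lambda)}$ for every $\lambda\in(0,1)$, so $C\ge c_K$.
Theorems~\ref{thm:two}--\ref{thm:harris} are now fully proved.

\section{Examples and applications}\label{sec:examples}

\subsection{Why a dilation is needed}
Take the uniform measure on $B_1^{2k}$, and put $r=\frac12-k^{-1/2}$ with $k$
large. Let $A$ and $B$ require that the first and the last $k$ coordinates,
respectively, have $\ell_1$ norm at most $r$. By \eqref{eq:binomial} and the
central limit theorem, $\mu(A)=\mu(B)$ tends to a positive limit. On the other
hand,
\[
 \mu(A\cap B)\le(2r)^{2k}\le e^{-4\sqrt k}.
\]
So without a dilation, no universal exponent and no universal multiplicative
constant can repair the correlation inequality.

\subsection{Orlicz balls with several constraints}
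Let $\mu$ be one of the weighted Orlicz measures of \cite{BMM}, or any other
unconditional log-concave measure. Consider additional constraints
$\Phi_i(x)=\sum_j\phi_{ij}(|x_j|)\le E_i$, where $E_i>0$ and the $\phi_{ij}$ are
continuous and nondecreasing with $\phi_{ij}(0)=0$. They may overlap arbitrarily
and need not be convex. Theorem~\ref{thm:harris} gives
\[
 \PP\bigl(\Phi_i(X/e)\le E_i\text{ for all }i\bigr)
 \ge\prod_i\PP\bigl(\Phi_i(X)\le E_i\bigr).
\]
If $\mu$ is uniform on a generalized Orlicz ball and the solid sets $A_i$ depend
on disjoint groups of coordinates, negative association \cite{PW} supplies the
opposite bound. Together,
\[
 \prod_i\mu(A_i/e)\le\mu\Bigl(\bigcap_iA_i\Bigr)\le\prod_i\mu(A_i).
\]
Decreasing events on disjoint blocks are therefore independent up to a dilation
by $e$, and this constant is optimal.

\subsection{Small balls for canonical processes}
The following estimate is due to Talagrand \cite{Tal93} in the Gaussian case.
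The chaining argument is the usual one, with Theorem~\ref{thm:slabs} in place of
the Gaussian \v Sid\'ak--Khatri inequality.

\begin{corollary}\label{cor:smallball}
Let $\mu$ be even, and equip a finite set $T\subset\R^d$ with the metric
$\|\ip{s-t}X\|_2$. Let $\alpha>0$. Suppose that, for every $0<r\le1$, the set $T$
is covered by at most $r^{-\alpha}$ closed balls of radius $r$ centred in $T$.
Then
\[
 \PP\Bigl(\max_{s,t\in T}|\ip{s-t}X|\le33r\Bigr)\ge\exp(-C_\alpha r^{-\alpha}),
 \qquad0<r\le1,
\]
where $C_\alpha$ depends only on $\alpha$.
\end{corollary}
\begin{proof}
An even log-concave density $p$ of variance $\sigma^2$ has
$p(0)\ge1/(\sqrt{12}\,\sigma)$. If $\xi$ has this density, log-concavity of its
tail gives $\PP(|\xi|>b)\le e^{-2p(0)b}\le e^{-b/(2\sigma)}$.

Choose $2^{-k}$-nets $T_k\subset T$ with $|T_k|\le2^{\alpha k}$, for $k\ge0$.
Then $T_0$ is a single point and $T_k=T$ for large $k$. Join each point of $T_k$,
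$k\ge1$, to a point of $T_{k-1}$ at distance at most $2^{1-k}$. Choose $j\ge0$
with $2^{-j}\le r<2^{1-j}$, and put $b_k=2^{-j-|k-j|/2}$. Then $\sum_kb_k\le6r$.

If every increment along a link of level $k$ is at most $eb_k$ in absolute value,
then all increments over $T$ are at most $12er\le33r$. By \eqref{eq:sidak}, the
negative logarithm of the probability of this event is at most
\[
 2^{\alpha j}\sum_{l\in\mathbb Z}2^{\alpha l}
 \Bigl[-\log\Bigl(1-\exp\bigl(-\tfrac14\,2^{\,l-|l|/2}\bigr)\Bigr)\Bigr].
\]
The bracket grows linearly as $l\to-\infty$ and decays doubly exponentially as
$l\to+\infty$. The series therefore converges, and
$2^{\alpha j}\le(2/r)^\alpha$.
\end{proof}

\subsection{Volumes of intersections}
For a symmetric convex body $B$, Theorem~\ref{thm:main} reads
\[
 \frac{|B\cap\kappa\bigcap_iA_i|}{|B|}\ge\prod_i\frac{|B\cap A_i|}{|B|}.
\]
No factor exponential in the dimension is lost for each new set. Applying
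Theorem~\ref{thm:slabs} to $d$ thin coordinate slabs gives
$e^d|B|^{d-1}\ge\prod_j|B\cap e_j^\perp|$. This is Meyer's inequality
\cite{Meyer}, with his constant $d^d/d!$ replaced by the slightly larger $e^d$.

\section{The scope of the results}\label{sec:scope}
We have not determined the optimal dilation in Theorem~\ref{thm:main}(a). Our
results place it between $e$ and $2+2\sqrt2$, and we expect it to be $e$. We also
do not know whether general symmetric convex sets admit a dilation $1+\eps$ at
the price of an exponent depending only on $\eps$. Theorems~\ref{thm:slabs}
and~\ref{thm:harris} establish this for slabs and for the unconditional case.

Log-concavity enters through the fibre measures, the centring lemma and the
pointwise inequality \eqref{eq:hypothesis}. We use neither the recent
dimension-free Poincar\'e inequality nor the comparison of weak and strong
moments. Conversely, our theorems are lower bounds for intersections of dilated
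sets. They do not give concentration around a median, and they do not settle the
infimum convolution conjecture of Lata\l a and Wojtaszczyk \cite{LW}.

\section*{Summary of notation}
\addcontentsline{toc}{section}{Summary of notation}
\begin{center}
\begin{tabular}{@{}p{0.2\textwidth}p{0.73\textwidth}@{}}
\toprule
Symbol & Meaning\\
\midrule
$\mu$, $f$, $X$ & Log-concave measure, its density, and a vector with that law.\\
$\kappa$, $c_K$ & The constants $2+2\sqrt2$ and $e(1-1/K)^{K-1}$.\\
$H$, $I$, $\mathsf H$ & Relative entropy, mutual information and Shannon entropy.\\
$(B,h)$-label & A vector $L$ with $X-L\in B$ and $I(X;L)\le h$.\\
$\sigma_s$ & Law of one copy of $X$ given that its sum with an independent copy is $s$.\\
$\wedge$ & Coordinatewise minimum.\\
\bottomrule
\end{tabular}
\end{center}

\begin{thebibliography}{99}
\addcontentsline{toc}{section}{References}
\small

\bibitem{AGS}
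L. Ambrosio, N. Gigli and G. Savar\'e, \emph{Gradient Flows in Metric Spaces and
in the Space of Probability Measures}, 2nd ed., Birkh\"auser, 2008.

\bibitem{Anderson}
T. W. Anderson, \emph{The integral of a symmetric unimodal function over a
symmetric convex set and some probability inequalities}, Proc. Amer. Math. Soc.
\textbf{6} (1955), 170--176.

\bibitem{BMM}
W. Bednorz, R. Martynek and R. Meller, \emph{Sudakov minoration for weighted
Orlicz balls}, arXiv:2609.19908.

\bibitem{BMM2}
W. Bednorz, R. Martynek and R. Meller, \emph{Sudakov minoration for unconditional
log-concave vectors}, arXiv:2609.31782.

\bibitem{BKL}
P. Bizeul, B. Klartag and J. Lehec, \emph{Presenting a proof of the
Kannan--Lov\'asz--Simonovits conjecture}, arXiv:2610.05474.

\bibitem{Borell}
C. Borell, \emph{Convex set functions in $d$-space}, Period. Math. Hungar.
\textbf{6} (1975), 111--136.

\bibitem{CG}
D. Cordero-Erausquin and N. Gozlan, \emph{Transport proofs of weighted Poincar\'e
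inequalities for log-concave distributions}, Bernoulli \textbf{23} (2017),
134--158.

\bibitem{DFMS}
S. Dereich, F. Fehringer, A. Matoussi and M. Scheutzow, \emph{On the link between
small ball probabilities and the quantization problem for Gaussian measures on
Banach spaces}, J. Theoret. Probab. \textbf{16} (2003), 249--265.

\bibitem{ENT}
A. Eskenazis, P. Nayar and T. Tkocz, \emph{Gaussian mixtures: entropy and
geometric inequalities}, Ann. Probab. \textbf{46} (2018), 2908--2945.

\bibitem{Harris}
T. E. Harris, \emph{A lower bound for the critical probability in a certain
percolation process}, Proc. Cambridge Philos. Soc. \textbf{56} (1960), 13--20.

\bibitem{HWW}
X. Hu, H. Wang and X. Wu, \emph{Majorizing measures for canonical processes with
log-concave tails}, arXiv:2609.13959.

\bibitem{Khatri}
C. G. Khatri, \emph{On certain inequalities for normal distributions and their
applications to simultaneous confidence bounds}, Ann. Math. Statist. \textbf{38}
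(1967), 1853--1867.

\bibitem{LM}
R. Lata\l a and D. Matlak, \emph{Royen's proof of the Gaussian correlation
inequality}, in Geometric Aspects of Functional Analysis, Lecture Notes in Math.
\textbf{2169}, Springer, 2017, 265--275.

\bibitem{LW}
R. Lata\l a and J. O. Wojtaszczyk, \emph{On the infimum convolution inequality},
Studia Math. \textbf{189} (2008), 147--187.

\bibitem{LP}
T. M. Lewis and G. Pritchard, \emph{Correlation measures}, Electron. Comm.
Probab. \textbf{4} (1999), 77--85.

\bibitem{Li}
W. V. Li, \emph{A Gaussian correlation inequality and its applications to small
ball probabilities}, Electron. Comm. Probab. \textbf{4} (1999), 111--118.

\bibitem{McCann}
R. J. McCann, \emph{A convexity principle for interacting gases}, Adv. Math.
\textbf{128} (1997), 153--179.

\bibitem{Meyer}
M. Meyer, \emph{A volume inequality concerning sections of convex sets}, Bull.
London Math. Soc. \textbf{20} (1988), 151--155.

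\bibitem{PW}
M. Pilipczuk and J. O. Wojtaszczyk, \emph{The negative association property for
the absolute values of random variables equidistributed on a generalized Orlicz
ball}, Positivity \textbf{12} (2008), 421--474.

\bibitem{Prekopa}
A. Pr\'ekopa, \emph{On logarithmic concave measures and functions}, Acta Sci.
Math. (Szeged) \textbf{34} (1973), 335--343.

\bibitem{RS}
C. A. Rogers and G. C. Shephard, \emph{Convex bodies associated with a given
convex body}, J. London Math. Soc. \textbf{33} (1958), 270--281.

\bibitem{Royen}
T. Royen, \emph{A simple proof of the Gaussian correlation conjecture extended to
some multivariate gamma distributions}, Far East J. Theor. Stat. \textbf{48}
(2014), 139--145.

\bibitem{SSZ}
G. Schechtman, T. Schlumprecht and J. Zinn, \emph{On the Gaussian measure of the
intersection}, Ann. Probab. \textbf{26} (1998), 346--357.

\bibitem{Sidak}
Z. \v Sid\'ak, \emph{Rectangular confidence regions for the means of multivariate
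normal distributions}, J. Amer. Statist. Assoc. \textbf{62} (1967), 626--633.

\bibitem{Tal93}
M. Talagrand, \emph{New Gaussian estimates for enlarged balls}, Geom. Funct.
Anal. \textbf{3} (1993), 502--526.

\bibitem{Tal96}
M. Talagrand, \emph{Transportation cost for Gaussian and other product measures},
Geom. Funct. Anal. \textbf{6} (1996), 587--600.

\bibitem{Villani}
C. Villani, \emph{Optimal Transport: Old and New}, Springer, 2009.

\bibitem{Zhang}
H. Zhang, \emph{Weak and strong moments of log-concave measures},
arXiv:2611.18867.

\end{thebibliography}
\end{document}
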